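\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sR}{\mathscr R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{The Reachable Space of the Heat Equation on Bounded $C^2$ Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
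We determine the reachable space of the heat equation with square integrable Dirichlet boundary controls on every bounded $C^2$ domain in dimension $n\geq2$. A state is reachable if and only if it is an average, taken over the exterior tangent balls of a fixed radius, of translates of functions from one explicit weighted Bergman space. The proof splits a solution into solutions with boundary data of negative regularity, which are controlled by power weights. As an application, we show that potentials which are holomorphic in a large ball leave the reachable space unchanged, whatever their size.
\end{abstract}

\maketitle

\section{Introduction}
Over the past decade, complex analysis has become the main tool for describing the states which a parabolic equation can attain under boundary control. The basic example is
\begin{align}\label{Eq:Heat}
\begin{aligned}
 \partial_tu-\Delta u&=0\quad\text{in }(0,T)\times\Omega,\\
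 u&=g\quad\text{on }\Gamma_T:=(0,T)\times\partial\Omega,\\
 u(0,\cdot\,)&=0,
\end{aligned}
\end{align}
where $\Omega\subset\R^n$ is a bounded domain and $g\in L_2(\Gamma_T)$. The set $\sR$ of all final states $u(T,\cdot\,)$ is called the reachable space. It does not depend on $T$. The problem of describing it goes back to Fattorini and Russell \cite{FR}, and it has been solved for intervals in \cite{HO,KNT,Or}. For $n\geq2$ we know of no exact description in the literature for any bounded domain. Strohmaier and Waters \cite{SW} state the characterization for general domains as an open question. Ervedoza and Tendani-Soler \cite{ET} point out that the known two-sided inclusions concern only balls, and they single out the influence of the geometry as an important challenge.

In this paper, we give an exact description for all bounded domains with $C^2$ boundary. Let $\nu$ be the outer unit normal and $\sigma$ the surface measure. For a small $r>0$ and a large $R>0$ consider
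\[
 D=\{z=x+iy\in\C^n: |x|-|y|>r,\ |z|<R\}.
\]
We prove in Theorem~\ref{Thm:Main} that $f$ is reachable if and only if
\begin{equation}\label{Eq:Intro1}
 f(x)=\int_{\partial\Omega}F_w\big(x-w-r\nu(w)\big)\,d\sigma(w)\quad(x\in\Omega)
\end{equation}
for a measurable family of holomorphic functions $F_w\colon D\to\C$ with
\begin{equation}\label{Eq:Intro2}
 \int_{\partial\Omega}\int_D|F_w(x+iy)|^2\,|y|^{-\frac{n-1}{2}}\,dx\,dy\,d\sigma(w)<\infty.
\end{equation}
Moreover, the least value of \eqref{Eq:Intro2} is comparable to the least energy $\|g\|^2_{L_2(\Gamma_T)}$ of a control which produces $f$.

Our use of power weights is related to an idea of Hummel \cite{Hu}. There, Poisson operators are read as functions of the distance to the boundary whose values are smoothing operators in the tangential variables. A lack of tangential regularity of the boundary data can then be paid for by a power of this distance, so that data of negative order become as accessible as smooth data. Although our controls lie in $L_2$, a similar exchange appears in the proof. At distance $d$ from the boundary, the tangent balls belonging to a boundary cap of measure $d^{(n-1)/2}$ are practically indistinguishable. If a solution is distributed evenly over such caps, then the weight $d^{-1}$, which formally corresponds to $L_2$ data, is replaced by $d^{(n-3)/2}$. In the scale of \cite{Hu}, this weight corresponds to boundary data of order $-\frac{n-1}{4}$. It turns out that for exactly this weight the heat flow outside a ball satisfies an energy identity in a Bergman space. We never need to take traces of the individual pieces. Only their average has to have boundary values in $L_2$.

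The material is organized as follows:
\begin{itemize}
 \item Section \ref{Sec:Prelim} collects known facts on the control problem, the geometry of tangent balls and some weighted estimates for the heat equation.
 \item Section \ref{Sec:Bergman} introduces the Bergman spaces and proves a separation of singularities for them.
 \item Section \ref{Sec:Flow} is the core of the argument. It contains the energy identity and the resulting mapping properties outside a ball.
 \item Section \ref{Sec:Reach} contains the characterization of $\sR$.
 \item In Section \ref{Sec:Potential} we deduce that $\sR$ is invariant under holomorphic multipliers and that it is not affected by holomorphic potentials.
\end{itemize}

\subsection*{Comments on the Form of the Result}
The description \eqref{Eq:Intro1} is of the same kind as the sum formulas of \cite{KNT,Or} on an interval, with the sum over the two endpoints replaced by an integral over the boundary. In particular, the family $(F_w)$ is not unique, and we do not identify $\sR$ with a Bergman space on a single domain. What matters is that the $F_w$ are subject to no condition other than holomorphy and size. This distinguishes \eqref{Eq:Intro1} from a representation by layer potentials, and it is the reason for the results in Section \ref{Sec:Potential}. We do not treat Lipschitz boundaries, controls acting on a part of the boundary, or first order perturbations, and we make no attempt to optimize $R$.

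\subsection*{Comparison to Earlier Works}
On an interval, Martin, Rosier and Rouchon \cite{MRR} placed $\sR$ between two spaces of holomorphic functions. After the improvements in \cite{DE,HKT}, it was identified with a sum of two Bergman spaces by Orsoni \cite{Or} and by Kellay, Normand and Tucsnak \cite{KNT}. Hartmann and Orsoni \cite{HO} then showed that this sum is the Bergman space of a square. These exact results rest on an isometry for the half line due to Aikawa, Hayashi and Saitoh \cite{AHS}. We refer to \cite{Tu} for a survey and to \cite{Gl,MRT} for recent developments in one dimension.

For $n\geq2$, a subspace of $\sR$ was described by eigenfunction expansions in \cite{FZ}. The work closest to ours is \cite{SW}. It shows that reachable states extend holomorphically to
\[
 \widehat\Omega=\{x+iy:x\in\Omega,\ |y|<\operatorname{dist}(x,\partial\Omega)\}.
\]
It also shows that, if $\Omega$ is a ball, all functions which are holomorphic near the closure of $\widehat\Omega$ are reachable. In \cite{ET} these two inclusions are extended to equations with lower order terms, again on a ball. Equality of the reachable spaces with and without a potential was proved in \cite{ELT} for small potentials on an interval. Our Theorem~\ref{Thm:Potential} gives equality in every dimension $n\geq2$, on every $C^2$ domain and without smallness. In return, it needs holomorphy of the potential on a larger set than \cite{ELT,ET}.

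Several of our tools come from these works. The Wick rotation is taken from \cite{SW}, the use of the $\bar\partial$-equation to separate singularities from \cite{HO,Or}, and the restriction of the semigroup to $\sR$ from \cite{ELT}. Our energy identity is a counterpart of the isometry in \cite{AHS}. It is related to \'Asgeirsson's mean value theorem for the ultrahyperbolic equation, see \cite{Ho2}, and its weight is of the Legendre type known from the theory of Riemann functions, see \cite{Co}.

\subsection*{Notations and Assumptions}
Throughout, $n\geq2$ and
\[
 \kappa:=\frac{n-3}{2},\qquad\gamma:=\frac{3n-5}{2}.
\]
Thus $\kappa\geq-\frac12$, $\gamma>0$ and $\kappa+\gamma=2n-4$. For $z=x+iy\in\C^n$ we write
\[
 z^2:=\sum_jz_j^2,\qquad a:=|x|,\qquad b:=|y|,\qquad\delta=\delta(x):=\big||x|-1\big|.
\]
Real balls are denoted by $B(c,s)$, and $\B_s:=\{z\in\C^n:|z|<s\}$. Integrals over open subsets of $\C^n$ are taken with respect to Lebesgue measure. The heat kernel is $G(t,z)=(4\pi t)^{-n/2}e^{-z^2/4t}$ for $t>0$, and it is $0$ for $t\leq0$. On holomorphic functions, $\Delta$ means $\sum_j\partial_{z_j}^2$. The symbols $\lesssim$ and $\eqsim$ denote estimates up to constants which may depend on $\Omega$ and on fixed parameters. Finally, $d(x):=\operatorname{dist}(x,\partial\Omega)$.

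\begin{assumption}\label{Assump}
The set $\Omega\subset\R^n$ is a bounded domain with $C^2$ boundary. The number $r>0$ is so small that $(w,s)\mapsto w+s\nu(w)$ is a $C^1$-diffeomorphism from $\partial\Omega\times(-3r,3r)$ onto $\{d<3r\}$, and that $s$ is the signed distance to $\partial\Omega$ and of class $C^2$ there.
\end{assumption}

All sufficiently small $r$ have this property. Since $\sR$ does not depend on $T$, a parabolic dilation allows us to take $r=1$, and we do so from now on. We fix $L_0\geq1$ with $\overline\Omega\subset B(0,L_0)$ and put
\[
 c_w:=w+\nu(w),\qquad d_w(x):=|x-c_w|-1,\qquad\Omega^+:=\{x\notin\overline\Omega:d(x)<1\}.
\]

\section{Preliminaries}\label{Sec:Prelim}

\subsection{The Input Map}
Let $\Delta_D$ be the Dirichlet Laplacian on $\Omega$, and let $\Phi_tg:=u(t)$ denote the solution of \eqref{Eq:Heat}. We use the following known results.

\begin{proposition}\label{Prop:Known}
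\begin{enumerate}[(a)]
 \item The map $g\mapsto\Phi_{(\cdot)}g$ is bounded from $L_2(\Gamma_T)$ to $C([0,T];H^{-1}(\Omega))$, and
 \begin{equation}\label{Eq:Composition}
  \Phi_{s+t}g=e^{t\Delta_D}\Phi_sg+\Phi_t[g(s+\cdot\,)].
 \end{equation}
 The solution with initial value $u_0\in H^{-1}(\Omega)$ is $e^{t\Delta_D}u_0+\Phi_tg$.
 \item Let $T>0$ and $q\in L_\infty((0,T)\times\Omega)$. For the equation $\partial_tu-\Delta u+qu=0$, every initial value in $L_2(\Omega)$ can be steered to $0$ at time $T$ by a Dirichlet control in $L_2(\Gamma_T)$. The space $\sR=\Phi_TL_2(\Gamma_T)$ does not depend on $T$.
 \item For every $g\in L_2(\Gamma_1)$ there is an $h\in L_2(\Gamma_1)$ with $\|h\|\lesssim\|g\|$ and
 \[
  (\Phi_1g)(x)=\int_0^1\int_{\partial\Omega}\partial_{\nu(p)}G(t,x-p)\,h(t,p)\,d\sigma(p)\,dt\quad(x\in\Omega).
 \]
 \item Every function which is holomorphic near $\{|x|+|y|\leq L_0\}$ agrees on $B(0,L_0)$ with the value at time $T$ of a solution of the heat equation in $(0,T]\times B(0,L_0)$.
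\end{enumerate}
\end{proposition}
\begin{proof}
For (a) see \cite[Sections 4.2 and 10.7]{TW}, and for (b) see \cite{FI} and \cite{Se}. Part (c) is the classical solution of the Dirichlet problem by a double layer potential, see \cite{FaRi} and \cite[Chapter 9]{Kr}. On a $C^2$ boundary it amounts to a Volterra equation of the second kind whose kernel has norm $O(t^{-1/2})$ on $L_2(\partial\Omega)$. Part (d) is \cite[Theorem 1]{SW}.
\end{proof}

We equip $\sR$ with the Hilbert space norm $\|f\|_{\sR}:=\min\{\|g\|_{L_2(\Gamma_1)}:\Phi_1g=f\}$. Then $\sR\hookrightarrow H^{-1}(\Omega)$. By the closed graph theorem, other time horizons give equivalent norms. By (b), smoothing and the closed graph theorem, $e^{T\Delta_D}$ is bounded from $H^{-1}(\Omega)$ to $\sR$. Hence every smooth solution $V$ of the heat equation on $[0,T]\times\overline\Omega$ satisfies
\begin{equation}\label{Eq:SmoothReach}
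 \|V(T)\|_{\sR}\lesssim\|V(0)\|_{H^{-1}(\Omega)}+\|V\|_{L_2(\Gamma_T)}.
\end{equation}
Together with (d), interior regularity and the closed graph theorem, this also gives
\begin{equation}\label{Eq:BallReach}
 H^\infty(\B_{L_0+1})\hookrightarrow\sR.
\end{equation}

\subsection{Tangent Balls}
\begin{lemma}\label{Lemma:Geometry}
\begin{enumerate}[(a)]
 \item For $x\in\Omega$ we have $d_w(x)\geq d(x)$ and
 \[
  \int_{\partial\Omega}d_w(x)^{-\kappa}\,d\sigma(w)\lesssim1,\qquad\int_{\partial\Omega}d_w(x)^{-\kappa-2}\,d\sigma(w)\lesssim d(x)^{-1}.
 \]
 \item For $x\in\Omega^+$ we have
 \[
  \int_{\partial\Omega}\max\{0,-d_w(x)\}^\gamma\,d\sigma(w)\gtrsim d(x)^{2n-3}.
 \]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w_0\in\partial\Omega$ be a point nearest to $x$. We use that $\sigma(B(w_0,s)\cap\partial\Omega)\eqsim s^{n-1}$ for $0<s\leq\operatorname{diam}\Omega$.

(a) The ball $B(w+2\nu(w),2)$ contains $B(c_w,1)$ and does not meet $\Omega$. This gives $d_w(x)\geq d(x)$ and $4(x-w)\cdot\nu(w)\leq|x-w|^2$. Therefore
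\[
 |x-c_w|^2-1=|x-w|^2-2(x-w)\cdot\nu(w)\geq\tfrac12|x-w|^2\geq\tfrac18|w-w_0|^2,
\]
so that $d_w(x)\gtrsim d(x)+|w-w_0|^2$. Both estimates follow, since $d_w$ is bounded on $\Omega$, $2\kappa<n-1$ and $\kappa+2=\frac{n+1}{2}$.

(b) Write $x=w_0+s\nu(w_0)$ with $s=d(x)\in(0,1)$. As the boundary is $C^2$, the quantities $(w-w_0)\cdot\nu(w)$, $(w-w_0)\cdot\nu(w_0)$ and $1-\nu(w)\cdot\nu(w_0)$ are $O(|w-w_0|^2)$. Hence
\[
 |x-c_w|^2\leq(1-s)^2+C|w-w_0|^2\leq1-\tfrac s2\quad\text{if }|w-w_0|^2\leq\tfrac{s}{2C}.
\]
Thus $-d_w(x)\geq s/4$ on a set of measure $\gtrsim s^{(n-1)/2}$. It remains to note that $\gamma+\frac{n-1}2=2n-3$.
\end{proof}

\subsection{Weighted Estimates for the Heat Equation}
\begin{lemma}\label{Lemma:Real}
\begin{enumerate}[(a)]
 \item Let $O\in\{\Omega,\Omega^+\}$ and let $V$ be a smooth solution of the heat equation on $[t_0,t_1]\times\overline O$. Then
 \[
  \int_{t_0}^{t_1}\!\!\int_{\partial\Omega}|V|^2\lesssim\int_{t_0}^{t_1}\!\!\int_O\big(|V|^2+d\,|\nabla V|^2\big)+\int_Od\,|V(t_1)|^2.
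 \]
 \item If $\varphi$ is a smooth solution of the heat equation on $[0,2]\times\R^n$, then
 \[
  \int_0^1\!\!\int_{\partial\Omega}|\nabla\varphi|^2\lesssim\sum_{|\alpha|\leq n}\int_0^2\!\!\int_{\Omega^+}d^{2n-3}|\partial^\alpha\varphi|^2.
 \]
 \item Let $\Lambda>1$ and $A_\Lambda:=\{1<|x|<\Lambda\}$. If $U$ is a smooth solution of the heat equation on $[-1,0]\times\{|x|\geq1\}$, then
 \[
  \sup_{-\frac12\leq t\leq0}\int_{A_\Lambda}\delta^{\kappa+2}|U(t)|^2+\int_{-\frac12}^0\int_{A_\Lambda}\delta^{\kappa+2}|\nabla U|^2\lesssim\int_{-1}^0\int_{A_{\Lambda+1}}\delta^\kappa|U|^2.
 \]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\varrho=d\,\chi(d)$, where $\chi\in C_c^\infty([0,1))$, $0\leq\chi\leq1$ and $\chi=1$ near $0$. Since $\partial_t|V|^2=\Delta|V|^2-2|\nabla V|^2$, Green's formula gives
\[
 \int_{\partial\Omega}|V|^2=\frac{d}{dt}\int_O\varrho|V|^2+2\int_O\varrho|\nabla V|^2-\int_O|V|^2\Delta\varrho.
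\]
Integration in time yields the claim.

(b) Apply (a) with $O=\Omega^+$ and $t_0=0$ to the components of $\nabla\varphi$, and average over $t_1\in(1,2)$. This bounds the left side by $\int_0^2\int_{\Omega^+}(|\nabla\varphi|^2+d|\nabla^2\varphi|^2)$. Along the normals we use Hardy's inequality
\[
 \int_0^1s^\lambda|h|^2\,ds\lesssim\int_0^1s^{\lambda+2}(|h|^2+|h'|^2)\,ds\quad(\lambda\geq0).
\]
One application to $\nabla\varphi$ leads to the bound $\sum_{|\alpha|\leq2}\int_0^2\int_{\Omega^+}d|\partial^\alpha\varphi|^2$. A further $n-2$ applications give the assertion.

(c) Let $\vartheta=\delta^{(\kappa+2)/2}\chi$. Here $\chi$ is a smooth cutoff which equals $1$ on $[-\frac12,0]\times A_\Lambda$ and vanishes for $t=-1$ and for $|x|\geq\Lambda+1$. Testing the equation with $\vartheta^2\overline U$ gives
\[
 \frac d{dt}\int\vartheta^2|U|^2+\int\vartheta^2|\nabla U|^2\leq\int\big(|\partial_t(\vartheta^2)|+4|\nabla\vartheta|^2\big)|U|^2\lesssim\int_{A_{\Lambda+1}}\delta^\kappa|U|^2.\qedhere
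\]
\end{proof}

\subsection{Legendre Functions}
For $\lambda\geq-\frac12$ let $P_\lambda$ be the Legendre function of the first kind on $[1,\infty)$. It is smooth and positive, and it satisfies
\begin{equation}\label{Eq:Legendre}
\begin{gathered}
 (\xi^2-1)P_\lambda''+2\xi P_\lambda'=\lambda(\lambda+1)P_\lambda,\qquad P_\lambda(1)=1,\\
 P_{\lambda+1}'=(\lambda+1)P_\lambda+\xi P_\lambda'.
\end{gathered}
\end{equation}
As $\xi\to\infty$, it is asymptotic to a positive multiple of $\xi^\lambda$ if $\lambda>-\frac12$, and of $\xi^{-1/2}\log\xi$ if $\lambda=-\frac12$. These asymptotics may be differentiated; see \cite[Chapter 14]{NIST}. In particular,
\begin{equation}\label{Eq:LegendreBounds}
 \xi^\kappa\lesssim P_\kappa(\xi),\qquad P_\kappa(\xi)+|P_\kappa'(\xi)|\lesssim\xi^{\kappa+\frac12},\qquad\lim_{\xi\to\infty}\xi^{-\kappa}P_{\kappa+1}'(\xi)\in(0,\infty).
\end{equation}

\section{Weighted Bergman Spaces Outside a Ball}\label{Sec:Bergman}

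\begin{definition}
Let $\cE:=\{z\in\C^n:a-b>1\}$. We denote by $\sB$ and $\sA_R$ the Hilbert spaces of holomorphic functions on $\cE$ and on $\cE\cap\B_R$, respectively, for which the norms
\[
 \|F\|_{\sB}^2:=\int_{\cE}|F|^2(ab)^{-\frac{n-1}2},\qquad\|F\|_{\sA_R}^2:=\int_{\cE\cap\B_R}|F|^2\,b^{-\frac{n-1}2}
\]
are finite.
\end{definition}

Restriction maps $\sB$ boundedly into $\sA_R$. We need two further weights on $\cE$, namely
\[
 \omega_1:=(a\delta)^{-\frac{n-1}2},\qquad\omega:=(ab)^{-\frac{n-1}2}P_\kappa(\xi),\quad\text{where }\xi:=\frac{a^2+b^2-1}{2ab}.
\]
On $\cE$ we have $b<\delta=a-1$. It follows that
\begin{equation}\label{Eq:Xi}
 \xi>1,\qquad\tfrac12\delta\leq b\xi\leq\delta.
\end{equation}

\begin{lemma}\label{Lemma:Weights}
For holomorphic $F$ on $\cE$ we have $\|F\|_{\sB}^2\eqsim\int_{\cE}|F|^2\omega_1\eqsim\int_{\cE}|F|^2\omega$.
\end{lemma}
\begin{proof}
By \eqref{Eq:LegendreBounds} and \eqref{Eq:Xi}, both $\omega$ and $(ab)^{-(n-1)/2}$ lie between constant multiples of $\omega_1$ and $\omega_1(\delta/b)^{n-1}$. It therefore suffices to show that
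\[
 \int_{b<\delta/2}|F|^2\omega_1(\delta/b)^{n-1}\lesssim\int_{\cE}|F|^2\omega_1.
\]
If $b<\delta/2$, then the ball of radius $\delta/8$ around $z$ lies in $\cE$, and $a$ and $\delta$ vary on it only by bounded factors. We estimate $|F(z)|^2$ by its mean over this ball and apply Fubini's theorem. The claim follows because the integral of $b^{1-n}$ over any ball of radius $s$ in $\C^n$ is $\lesssim s^{n+1}$.
\end{proof}

The next result says that the truncation at $|z|=R$ only adds functions which are holomorphic in a large ball.

\begin{proposition}\label{Prop:Separation}
For every $L\geq1$ there is an $R_0>L$ with the following property. For all $R\geq R_0$ there are bounded linear operators $\mathsf T_1\colon\sA_R\to\sB$ and $\mathsf T_2\colon\sA_R\to H^\infty(\B_L)$ such that $F=\mathsf T_1F+\mathsf T_2F$ on $\cE\cap\B_L$.
\end{proposition}
\begin{proof}
Let $\phi(\tau):=(2e^{2\tau}-1)^{1/2}$ for $\tau\geq0$. Then $\phi'\geq\phi\geq e^\tau$ and $\phi''=4e^{2\tau}(e^{2\tau}-1)\phi^{-3}\geq0$. Since $\Re z^2=(a+b)(a-b)$ and
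\[
 (\Re z^2)^2-(2|z|^2-1)=\big((a+b)^2-1\big)\big((a-b)^2-1\big),
\]
we have $\cE=\{|z|\geq1:\Re z^2>\phi(\log|z|)\}$.

Put $\rho:=R/3$. Let $\phi_\rho\colon\R\to\R$ agree with $\phi$ on $[\log\rho,\infty)$ and with the tangent of $\phi$ at $\log\rho$ on $(-\infty,\log\rho]$. This function is convex and increasing, so $\phi_\rho(\log|z|)-\Re z^2$ is plurisubharmonic on $\C^n$. Hence the open set
\[
 X:=\{z\in\C^n:\phi_\rho(\log|z|)-\Re z^2<0\}
\]
is pseudoconvex. It contains $\cE$ and coincides with $\cE$ outside $\B_\rho$. For $|z|\leq L+4\leq\rho/e$ we have $\phi_\rho(\log|z|)\leq\rho\big(1+\log\frac{L+4}{\rho}\big)$, which tends to $-\infty$ as $\rho\to\infty$. Thus $\B_{L+4}\subset X\cap\B_\rho$ if $R$ is large enough.

Choose $\chi\in C_c^\infty(\B_R)$ with $\chi=1$ on $\B_{2\rho}$. For $F\in\sA_R$, the form $\theta:=F\bar\partial\chi$, extended by zero, is smooth and $\bar\partial$-closed on $X$. The polynomial $M(z):=z^2+2\rho^2$ satisfies $|M|^2\gtrsim1+|z|^2$ on $X$, because $\Re z^2>|z|$ on $X\setminus\B_\rho$. By H\"ormander's theorem \cite[Theorem 4.4.2]{Ho1}, there is a function $v_0$ on $X$ with
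\[
 \bar\partial v_0=M^2\theta,\qquad\int_X|v_0|^2(1+|z|^2)^{-2}\leq\int_X|M^2\theta|^2\lesssim\|F\|_{\sA_R}^2.
\]
We take the solution for which the left integral is least, so that $v_0$ depends linearly on $F$. Then $v:=v_0/M^2$ satisfies $\bar\partial v=\theta$ and $\|v\|_{L_2(X)}\lesssim\|F\|_{\sA_R}$. It is holomorphic on $\B_{L+4}$, and therefore $|v|\lesssim\|F\|_{\sA_R}$ on $\B_{L+3}$.

Define $\mathsf T_2F:=v|_{\B_L}$ and $\mathsf T_1F:=\chi F-v$ on $\cE$. The latter function is holomorphic, and we estimate it with the weight $\omega_1$. On $\cE$ we have $\omega_1\leq b^{-(n-1)/2}$. This takes care of $\chi F$, and also of $v$ on $\cE\cap\{a<2\}\subset\B_3$. On the rest of $\cE$ we have $\omega_1\leq1$. Lemma~\ref{Lemma:Weights} now gives $\|\mathsf T_1F\|_{\sB}\lesssim\|F\|_{\sA_R}$.
\end{proof}

\section{The Heat Flow in Weighted Bergman Spaces}\label{Sec:Flow}

For $|x|>1$ let
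\[
 m(x):=|x|^{2-n}(|x|^2-1)^\kappa.
\]
Then $m\lesssim\delta^\kappa$, and $m\eqsim\delta^\kappa$ on bounded sets. We call $U$ a \emph{decaying solution} on $[t_0,t_1]$ if it has the following three properties:
\begin{itemize}
 \item it is smooth on $[t_0,t_1]\times\cE'$ for an open set $\cE'\supset\overline{\cE}$ and holomorphic in $z$;
 \item it satisfies $\partial_tU=\Delta U$;
 \item it decays exponentially on $\overline{\cE}$, together with its derivatives of order at most two in $z$, uniformly in $t$.
\end{itemize}

\begin{theorem}[Energy identity]\label{Thm:Energy}
There is a constant $c_n>0$ such that every decaying solution satisfies
\[
 \int_{\cE}|U(t_1)|^2\omega-\int_{\cE}|U(t_0)|^2\omega=c_n\int_{t_0}^{t_1}\int_{|x|>1}|U(t,x)|^2m(x)\,dx\,dt.
\]
\end{theorem}
\begin{proof}
The Cauchy--Riemann equations give $(\Delta_x-\Delta_y)|U|^2=4\Re(\overline U\Delta U)$, that is,
\[
 \partial_t|U|^2=\tfrac12(\Delta_x-\Delta_y)|U|^2.
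\]
The estimate $\omega\lesssim\omega_1(\delta/b)^{n-1}$ shows that exponentially decaying functions are integrable against $\omega$. So it suffices to prove, for fixed $t$, that $\int_{\cE}\omega\,(\Delta_x-\Delta_y)|U|^2$ is a fixed positive multiple of $\int_{|x|>1}|U|^2m$.

Let $v(a,b)$ be the mean of $|U|^2$ over $\{|x|=a\}\times\{|y|=b\}$. Put $\tilde v:=(ab)^{\kappa+1}v$ and $W:=P_\kappa(\xi)$. Since $n-1=2(\kappa+1)$, polar coordinates give
\[
 \int_{\cE}\omega\,(\Delta_x-\Delta_y)|U|^2=|S^{n-1}|^2\int_0^\infty\!\!\int_{1+b}^\infty W\,\mathcal L\tilde v\,da\,db,
\]
where
\[
 \mathcal L:=\partial_a^2-\partial_b^2-\kappa(\kappa+1)(a^{-2}-b^{-2}).
\]
A direct computation shows that
\[
 \xi_a^2-\xi_b^2=(a^{-2}-b^{-2})(\xi^2-1),\qquad\xi_{aa}-\xi_{bb}=2\xi(a^{-2}-b^{-2}).
\]
Hence $\mathcal LW=0$ by \eqref{Eq:Legendre}, and
\[
 W\mathcal L\tilde v=\partial_a(W\tilde v_a-W_a\tilde v)-\partial_b(W\tilde v_b-W_b\tilde v).
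\]
We integrate this over $\{b>\eta,\ a>1+b\}$ for $\eta>0$. On the line $a=1+b$ we have $W=1$, and therefore $W_a+W_b=0$. This line thus contributes
\[
 -\int_\eta^\infty(\tilde v_a+\tilde v_b)(1+b,b)\,db=\tilde v(1+\eta,\eta),
\]
which tends to $0$ as $\eta\to0$ because $\kappa+1>0$.

The line $b=\eta$ contributes $\int_{1+\eta}^\infty(W\tilde v_b-W_b\tilde v)(a,\eta)\,da$. From $\xi_b=-\xi/b+1/a$ and \eqref{Eq:Legendre} we obtain
\[
 W\tilde v_b-W_b\tilde v=a^{\kappa+1}b^\kappa P_{\kappa+1}'(\xi)\,v+(ab)^{\kappa+1}\big(P_\kappa(\xi)v_b-a^{-1}P_\kappa'(\xi)v\big).
\]
By \eqref{Eq:LegendreBounds} and \eqref{Eq:Xi}, the second term is $O\big(b^{1/2}a^{\kappa+1}\delta^{\kappa+1/2}(|v|+|v_b|)\big)$, so its integral tends to $0$. The first term is $O(a^{\kappa+1}\delta^\kappa|v|)$, which gives an integrable majorant since $\kappa>-1$. As $b\to0$ we have $b\xi\to(a^2-1)/2a$. Hence the first term converges to a fixed positive multiple of $a(a^2-1)^\kappa v(a,0)$. Finally,
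\[
 |S^{n-1}|\int_1^\infty a(a^2-1)^\kappa v(a,0)\,da=\int_{|x|>1}|U|^2m.\qedhere
\]
\end{proof}

We apply the identity twice. The first application shows that heat sources in the unit ball produce states in $\sB$. It is formulated in dual form.

\begin{proposition}\label{Prop:Forward}
Let $\psi\in C_c^\infty(\{|x|>1\})$ and $\varphi(t):=G(t,\cdot\,)*\psi$. Then
\[
 \sum_{|\alpha|\leq n}\int_0^2\!\!\int_{B(0,1)}\delta^\gamma|\partial^\alpha\varphi|^2\lesssim\sup_{\|F\|_{\sB}\leq1}\Big|\int_{\R^n}\psi F\,dx\Big|^2.
\]
\end{proposition}
\begin{proof}
Let $|\alpha|\leq n$ and $h\in C_c^\infty((0,2)\times B(0,1))$. Define
\[
 U(s,z):=\int_0^2\!\!\int(\partial^\alpha G)(t+s,z-p)\,h(t,p)\,dp\,dt\quad(-2\leq s\leq0).
\]
On the support of $h$ we have $|p|\leq\theta$ for some $\theta<1$. For $a-b>\theta$ it follows that $\Re(z-p)^2\geq(a-b-\theta)(a+b-\theta)$. Thus $U$ is a decaying solution with $U(-2)=0$. Theorem~\ref{Thm:Energy} and Lemma~\ref{Lemma:Weights} give
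\[
 \|U(0)\|_{\sB}^2\lesssim\int_{|x|>1}\delta^\kappa\|U(\,\cdot\,,x)\|_{L_2(-2,0)}^2\,dx.
\]
For real $x$ and $0<t<2$ we have $|\partial^\alpha G(t,x)|\lesssim t^{-n}e^{-|x|^2/8t}$. By Young's inequality in time,
\[
 \|U(\,\cdot\,,x)\|_{L_2(-2,0)}\lesssim\int_{B(0,1)}|x-p|^{2-2n}\|h(\,\cdot\,,p)\|_{L_2(0,2)}\,dp.
\]

We claim that the kernel $\mathcal K(x,p):=\delta(x)^{\kappa/2}\delta(p)^{\gamma/2}|x-p|^{2-2n}$ defines a bounded operator from $L_2(B(0,1))$ to $L_2(\{|x|>1\})$. As for the Hilbert type operator in \cite[Section 4]{Hu}, we use Schur's test. The integral of $|x-p|^{2-2n}$ over any sphere at distance $\tau$ from the fixed variable is $\lesssim\tau^{1-n}$. Since $\kappa,\gamma>-1$ and $\kappa+\gamma=2n-4$, we get
\begin{align*}
 \int_{|p|<1}\mathcal K(x,p)\,\delta(p)^{-\frac12}\,dp&\lesssim\delta(x)^{\frac\kappa2}\int_0^\infty\frac{s^{(\gamma-1)/2}\,ds}{(s+\delta(x))^{n-1}}\eqsim\delta(x)^{-\frac12},\\
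 \int_{|x|>1}\mathcal K(x,p)\,\delta(x)^{-\frac12}\,dx&\lesssim\delta(p)^{\frac\gamma2}\int_0^\infty\frac{s^{(\kappa-1)/2}\,ds}{(s+\delta(p))^{n-1}}\eqsim\delta(p)^{-\frac12}.
\end{align*}
This proves the claim. Consequently $\|U(0)\|_{\sB}^2\lesssim\iint\delta^{-\gamma}|h|^2$. Since
\[
 \int\psi\,U(0)\,dx=(-1)^{|\alpha|}\iint h\,\partial^\alpha\varphi,
\]
the assertion follows by taking the supremum over all $h$ with $\iint\delta^{-\gamma}|h|^2\leq1$.
\end{proof}

The second application solves the heat equation backwards from a state in $\sB$. To avoid boundary limits, we work with the approximations
\[
 F^{(j)}(z):=F\big((1+\tfrac1j)z\big)\,e^{-z^2/j}\quad(F\in\sB,\ j\in\N).
\]
They converge to $F$ locally uniformly on $\cE$. Moreover, $\|F^{(j)}\|_{\sB}\leq\|F\|_{\sB}$. Indeed, $\Re z^2>0$ on $\cE$, the set $\cE$ is mapped into itself by dilations with factor larger than $1$, and the weight of $\sB$ is homogeneous of degree $1-n$.

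\begin{proposition}\label{Prop:Backward}
For every $j\in\N$ there is a continuous linear operator
\[
 \mathsf W_j\colon\sB\to C^\infty([-1,0]\times\{|x|\geq1\})
\]
such that $U=\mathsf W_jF$ solves the heat equation, $U(0)=F^{(j)}$ and
\[
 \int_{-1}^0\int_{|x|>1}|U|^2m\leq C\|F\|_{\sB}^2.
\]
The constant $C$ depends only on $n$.
\end{proposition}
\begin{proof}
Let $\theta:=j/(j+1)$ and $\epsilon:=(1-\theta)/4$. The function $F^{(j)}$ is holomorphic on $\{a-b>\theta\}$, where $\Re z^2\geq\theta|z|$. By Cauchy's estimates, $F$ and its derivatives grow at most polynomially at a fixed distance from $\partial\cE$. Hence there is a $c>0$, depending on $j$, such that
\begin{equation}\label{Eq:Decay}
 |\partial^\alpha F^{(j)}(z)|\leq C_{j,\alpha}e^{-c|z|}\|F\|_{\sB}\quad(a-b\geq\theta+\epsilon).
\end{equation}

Let $\cE':=\{a-b>\theta+2\epsilon\}\supset\overline{\cE}$. For $z\in\cE'$, call a unit vector $e\in\R^n$ admissible if $x\cdot e-|y|>\theta+2\epsilon$. The admissible vectors form a nonempty connected spherical cap. Consider the contour $\mathcal C_e$ parametrized by
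\[
 \zeta=i\eta+\beta(\eta)e,\qquad\beta(\eta):=\sqrt{\epsilon^2+|\eta|^2}-\epsilon\qquad(\eta\in\R^n).
\]
Its Jacobian is bounded, and $\Re\zeta^2=-2\epsilon\beta(\eta)$. Since $\beta(\eta)\geq|\eta|-\epsilon$, we have $z+\mathcal C_e\subset\{a-b>\theta+\epsilon\}$ for admissible $e$. For $0<t\leq1$ put
\[
 U(-t,z):=\int_{\mathcal C_e}k_t(\zeta)F^{(j)}(z+\zeta)\,d\zeta_1\wedge\dots\wedge d\zeta_n,\qquad k_t(\zeta):=\frac{e^{\zeta^2/4t}}{i^n(4\pi t)^{n/2}}.
\]
The integrand is a closed $n$-form which decays exponentially. By Stokes' theorem, the integral does not depend on the admissible vector $e$. Since $e$ can be kept fixed locally, $U$ is holomorphic in $z\in\cE'$. We have $\partial_tk_t=-\Delta_\zeta k_t$, and two integrations by parts along $\mathcal C_e$ show that $U$ solves the heat equation.

Deforming $\mathcal C_e$ into $i\R^n$ through the contours $i\eta+s\beta(\eta)e$, $0\leq s\leq1$, shows that $k_t$ has integral $1$. Furthermore, $|k_t|=(4\pi t)^{-n/2}e^{-\epsilon\beta/2t}$ on $\mathcal C_e$, and $\beta(\e\eta)$ is bounded below by a positive multiple of $\min\{|\eta|^2,|\eta|\}$. So $(k_t)_{0<t\leq1}$ is an approximate identity on $\mathcal C_e$. Therefore $\partial^\alpha U(-t)\to\partial^\alpha F^{(j)}$ locally uniformly as $t\to0$. By the equation, $U$ is smooth up to time $0$.

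For $z\in\overline{\cE}$ we may take $e=x/|x|$. Then $|z+\zeta|\geq|x|\geq|z|/\sqrt2$ on $\mathcal C_e$, so the derivatives of $U$ satisfy bounds of the form \eqref{Eq:Decay}, uniformly in time. Thus $U$ is a decaying solution which depends continuously on $F$. Theorem~\ref{Thm:Energy} and Lemma~\ref{Lemma:Weights} yield
\[
 c_n\int_{-1}^0\int_{|x|>1}|U|^2m\leq\int_{\cE}|F^{(j)}|^2\omega\lesssim\|F^{(j)}\|_{\sB}^2\leq\|F\|_{\sB}^2,
\]
with constants that depend only on $n$.
\end{proof}

\section{The Reachable Space}\label{Sec:Reach}

We fix $L:=2L_0+2$ and the corresponding $R_0$ from Proposition~\ref{Prop:Separation}. Let $R\geq R_0$. For $F$ in $L_2(\partial\Omega;\sA_R)$ or in $L_2(\partial\Omega;\sB)$ we define
\[
 (\mathsf SF)(x):=\int_{\partial\Omega}F_w(x-c_w)\,d\sigma(w)\quad(x\in\Omega).
\]
This is a well-defined continuous function. Indeed, if $x$ ranges over a compact subset of $\Omega$, then $x-c_w$ stays in a compact subset of $\cE\cap\B_L$ by Lemma~\ref{Lemma:Geometry}~(a).

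\begin{proposition}\label{Prop:Synthesis}
The operator $\mathsf S$ maps $L_2(\partial\Omega;\sB)$ boundedly into $\sR$.
\end{proposition}
\begin{proof}
Let $F\in L_2(\partial\Omega;\sB)$ and $j\in\N$. Put
\[
 U_w(t,x):=(\mathsf W_jF_w)(t,x-c_w),\qquad V:=\int_{\partial\Omega}U_w\,d\sigma(w).
\]
Then $V$ is a smooth solution of the heat equation on $[-1,0]\times\overline\Omega$. The Cauchy--Schwarz inequality and Lemma~\ref{Lemma:Geometry}~(a) give, pointwise in $\Omega$,
\begin{align*}
 |V|^2&\lesssim\int_{\partial\Omega}d_w^{\kappa}|U_w|^2\,d\sigma(w),\\
 d\,|V|^2&\lesssim\int_{\partial\Omega}d_w^{\kappa+2}|U_w|^2\,d\sigma(w),\\
 d\,|\nabla V|^2&\lesssim\int_{\partial\Omega}d_w^{\kappa+2}|\nabla U_w|^2\,d\sigma(w).
\end{align*}
Note that $\Omega-c_w\subset A_L$ and $d_w(x)=\delta(x-c_w)$ for $x\in\Omega$. We integrate the three inequalities and use Lemma~\ref{Lemma:Real}~(c) and Proposition~\ref{Prop:Backward}. This yields
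\[
 \int_{-\frac12}^0\int_\Omega\big(|V|^2+d|\nabla V|^2\big)+\sup_{-\frac12\leq t\leq0}\int_\Omega d|V(t)|^2\lesssim\|F\|_{L_2(\partial\Omega;\sB)}^2,
\]
uniformly in $j$. By Lemma~\ref{Lemma:Real}~(a), the same bound holds for $\int_{-1/2}^0\int_{\partial\Omega}|V|^2$. It also holds for $\|V(-\frac12)\|_{H^{-1}}^2$, because Hardy's inequality on $H^1_0(\Omega)$ implies $\|v\|_{H^{-1}}\lesssim\|d\,v\|_{L_2}$. Now \eqref{Eq:SmoothReach} shows that $V(0)=\mathsf SF^{(j)}$ satisfies
\[
 \|\mathsf SF^{(j)}\|_{\sR}\lesssim\|F\|_{L_2(\partial\Omega;\sB)}
\]
uniformly in $j$. By dominated convergence, $\mathsf SF^{(j)}\to\mathsf SF$ locally uniformly in $\Omega$. A subsequence converges weakly in $\sR$, and hence in the sense of distributions. Therefore $\mathsf SF$ belongs to $\sR$ and satisfies the same estimate.
\end{proof}

\begin{proposition}\label{Prop:Analysis}
For every $f\in\sR$ there is an $F\in L_2(\partial\Omega;\sB)$ such that $\mathsf SF=f$ and $\|F\|_{L_2(\partial\Omega;\sB)}\lesssim\|f\|_{\sR}$.
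\end{proposition}
\begin{proof}
Let $\psi\in C_c^\infty(\Omega)$ and $\varphi(t):=G(t,\cdot\,)*\psi$. For $w\in\partial\Omega$ define $\Psi_w\in\sB$ by
\[
 \langle H,\Psi_w\rangle_{\sB}=\int_\Omega\psi(x)H(x-c_w)\,dx\quad(H\in\sB).
\]
Then $\Psi_w$ is continuous in $w$ and conjugate linear in $\psi$. For every $F\in L_2(\partial\Omega;\sB)$ we have $\langle F,\Psi\rangle=\int_\Omega\psi\,\mathsf SF$.

By Proposition~\ref{Prop:Known}~(c),
\[
 \Big|\int_\Omega\psi f\,dx\Big|\lesssim\|f\|_{\sR}\,\|\nabla\varphi\|_{L_2(\Gamma_1)}.
\]
We now use, in this order, Lemma~\ref{Lemma:Real}~(b), Lemma~\ref{Lemma:Geometry}~(b), and Proposition~\ref{Prop:Forward} for the function $\psi(\,\cdot+c_w)$. We obtain
\begin{align*}
 \|\nabla\varphi\|_{L_2(\Gamma_1)}^2&\lesssim\sum_{|\alpha|\leq n}\int_0^2\!\!\int_{\Omega^+}d^{2n-3}|\partial^\alpha\varphi|^2\\
 &\lesssim\int_{\partial\Omega}\sum_{|\alpha|\leq n}\int_0^2\!\!\int_{B(c_w,1)}|d_w|^\gamma|\partial^\alpha\varphi|^2\,dx\,dt\,d\sigma(w)\\
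 &\lesssim\int_{\partial\Omega}\|\Psi_w\|_{\sB}^2\,d\sigma(w).
\end{align*}
Thus $\Psi\mapsto\int_\Omega\psi f$ is a well-defined conjugate linear functional of norm $\lesssim\|f\|_{\sR}$ on a subspace of $L_2(\partial\Omega;\sB)$. By Riesz' theorem it has the form $\langle F,\Psi\rangle$ with $\|F\|\lesssim\|f\|_{\sR}$. This means that $\int_\Omega\psi f=\int_\Omega\psi\,\mathsf SF$ for all $\psi$.
\end{proof}

\begin{theorem}\label{Thm:Main}
Let Assumption \ref{Assump} hold and let $R\geq R_0$. For every $T>0$, the reachable space of \eqref{Eq:Heat} with controls in $L_2(\Gamma_T)$ is
\[
 \sR=\big\{\mathsf SF:F\in L_2(\partial\Omega;\sA_R)\big\}.
\]
Moreover, for $f\in\sR$ we have
\[
 \min\big\{\|g\|_{L_2(\Gamma_T)}:\Phi_Tg=f\big\}\eqsim\min\big\{\|F\|_{L_2(\partial\Omega;\sA_R)}:\mathsf SF=f\big\},
\]
with constants depending on $\Omega$, $R$ and $T$. Both statements remain true if $\sA_R$ is replaced by $\sB$.
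\end{theorem}
\begin{proof}
The statements for $\sB$ are Propositions \ref{Prop:Synthesis} and \ref{Prop:Analysis}. Since restriction from $\sB$ to $\sA_R$ is bounded, it remains to show that $\mathsf S$ maps $L_2(\partial\Omega;\sA_R)$ boundedly into $\sR$. By Proposition~\ref{Prop:Separation},
\[
 \mathsf SF=\mathsf S(\mathsf T_1F)+\int_{\partial\Omega}(\mathsf T_2F_w)(\,\cdot-c_w)\,d\sigma(w)\quad\text{on }\Omega.
\]
The first term is covered by Proposition~\ref{Prop:Synthesis}. Since $|c_w|\leq L_0+1$, the second term belongs to $H^\infty(\B_{L_0+1})$ with norm $\lesssim\|F\|$. It is therefore covered by \eqref{Eq:BallReach}.
\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
 \item Undoing the normalization $r=1$ gives \eqref{Eq:Intro1} and \eqref{Eq:Intro2}. In particular, the set of functions described there does not depend on $r$ and $R$, as long as $r$ is small and $R$ is large in terms of $\Omega$ and $r$.
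 \item For all $w$ we have $\widehat\Omega-c_w\subset\cE\cap\B_L$. By Minkowski's inequality, every reachable state therefore satisfies
 \[
  \int_{\widehat\Omega}|f|^2|y|^{-\frac{n-1}2}\lesssim\|f\|_{\sR}^2.
 \]
 This is a quantitative version of the extension result in \cite{SW}.
\end{enumerate}
\end{remark}

\section{Application to Equations with Potentials}\label{Sec:Potential}

Let $R_1:=R_0+L_0+2$.

\begin{corollary}\label{Cor:Multiplier}
If $q\in H^\infty(\B_{R_1})$ and $f\in\sR$, then $qf\in\sR$ and $\|qf\|_{\sR}\lesssim\|q\|_\infty\|f\|_{\sR}$.
\end{corollary}
\begin{proof}
The map $w\mapsto q(\,\cdot+c_w)$ is continuous with values in $H^\infty(\B_{R_0})$. We have $q\,\mathsf SF=\mathsf S\tilde F$ with $\tilde F_w=q(\,\cdot+c_w)F_w$. Now apply Theorem~\ref{Thm:Main} with $R=R_0$.
\end{proof}

\begin{remark}
Even the case $q(x)=x_1$ is not apparent from the equation. If $u(T)=f$, then the natural solution with final value $x_1f$ is $(x_1+2(t-T)\partial_1)u$. Its boundary values are in general one derivative too rough.
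\end{remark}

We now consider
\begin{align}\label{Eq:Potential}
\begin{aligned}
 \partial_tu-\Delta u+qu&=0\quad\text{in }(0,T)\times\Omega,\\
 u&=g\quad\text{on }\Gamma_T,\\
 u(0,\cdot\,)&=u_0,
\end{aligned}
\end{align}
with $q\in C([0,T];H^\infty(\B_{R_1}))$. Multiplication by $q(t)$ is bounded on $H^{-1}(\Omega)$. As usual, the solution is the unique $u\in C([0,T];H^{-1}(\Omega))$ with
\begin{equation}\label{Eq:Mild}
 u(t)=e^{t\Delta_D}u_0+\Phi_tg-\int_0^te^{(t-s)\Delta_D}q(s)u(s)\,ds.
\end{equation}

\begin{theorem}\label{Thm:Potential}
Let $T>0$, $q\in C([0,T];H^\infty(\B_{R_1}))$ and $u_0\in H^{-1}(\Omega)$. Then the set of all final states $u(T)$ of \eqref{Eq:Potential} with $g\in L_2(\Gamma_T)$ equals $\sR$. In particular, this holds for every polynomial or entire potential.
\end{theorem}
\begin{proof}
By \eqref{Eq:Mild}, solutions with $g=0$ belong to $L_2(\Omega)$ at positive times. Proposition~\ref{Prop:Known}~(b) thus shows that every initial value in $H^{-1}(\Omega)$ can be steered to $0$. By linearity, the set of final states does not depend on $u_0$.

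Extend controls by zero outside their time interval. Then $\Phi_tg=\Phi_T[g(\,\cdot+t-T)]$ for $t\leq T$, so $t\mapsto\Phi_tg$ is continuous with values in $\sR$. Applied with a larger horizon and combined with \eqref{Eq:Composition}, this shows that $e^{t\Delta_D}$ restricts to a strongly continuous semigroup on $\sR$. By Corollary~\ref{Cor:Multiplier}, the Volterra equation \eqref{Eq:Mild} with $u_0=0$ has a solution in $C([0,T];\sR)$. Hence all final states belong to $\sR$.

Conversely, let $\mathsf L\colon\sR\to L_2(\Gamma_T)$ be the bounded linear operator which assigns to each state its control of least norm. The operators
\[
 K(\tau):=\Phi_{T+\tau}\mathsf L\quad(-T\leq\tau\leq0)
\]
are strongly continuous on $\sR$, and $K(0)$ is the identity. Given $f\in\sR$, Picard iteration yields a solution $u\in C([0,T];\sR)$ of the backward Volterra equation
\[
 u(t)=K(t-T)f+\int_t^TK(t-s)\phi(s)\,ds,\qquad\phi(s):=q(s)u(s).
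\]
No smallness of $q$ is needed for this, and $u(T)=f$. Put $g_s:=(\mathsf L\phi(s))(\,\cdot+T-s)$, which depends continuously on $s$ as an element of $L_2(\Gamma_T)$. By \eqref{Eq:Composition},
\[
 e^{t\Delta_D}K(-s)\phi(s)+\Phi_tg_s=
 \begin{cases}
  K(t-s)\phi(s)&\text{if }t\leq s,\\
  e^{(t-s)\Delta_D}\phi(s)&\text{if }t\geq s.
 \end{cases}
\]
We integrate over $s\in(0,T)$ and add $K(t-T)f=\Phi_t\mathsf Lf$. This shows that $u$ satisfies \eqref{Eq:Mild} with the initial value $u(0)$ and the control $g=\mathsf Lf+\int_0^Tg_s\,ds\in L_2(\Gamma_T)$. So $f$ is a final state for one initial value, and therefore for all of them.
\end{proof}

\end{document}
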